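\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{convention*}{Convention}

\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfGa}{\mathbf{G}^{\mathrm{ad}}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\Ea}{E^{\mathrm{ad}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

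\title{Abstract homomorphic images of Chevalley groups and minimal topological fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the images of Chevalley groups with two root lengths under arbitrary homomorphisms into arbitrary topological groups, with no continuity assumption. Modulo its center, the closure of the image lies between the elementary group and the adjoint group over a topological ring. For simply laced groups this is false. It follows that the minimal group topologies on the adjoint group over a field correspond bijectively to the minimal ring topologies on the field. We also construct a strictly minimal topological field whose topology comes from no valuation or absolute value, which settles a problem going back to Nachbin.
\end{abstract}
\maketitle

\section{Introduction}

Let $\bfG$ be an algebraic group over a field $F$. We are interested in the ways in which $\bfG(F)$ can be mapped into a topological group.

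\begin{convention*}
Group topologies and ring topologies are Hausdorff. Rings are commutative and unital. Homomorphisms are not assumed to be continuous unless we say so.
\end{convention*}

A group topology is \emph{minimal} if no group topology is strictly coarser, and minimal ring topologies are defined in the same way. A topological group is \emph{sealed} if all its continuous homomorphisms have closed image. Bader and Gelander \cite{BG} proved that semisimple groups over local fields are sealed. Bader and Leibtag \cite{BL} determined which connected linear algebraic groups over a local field of characteristic zero are minimal, and which are sealed.

These theorems start from a locally compact topology on $F$ and concern maps that respect it. We remove both assumptions for the split simple groups with two root lengths.

Let $\Phi$ be a reduced irreducible root system of rank at least two. Let $\bfG$ and $\bfGa$ be the simply connected and the adjoint Chevalley group of type $\Phi$. For a ring $R$, let $E(R)\le \bfG(R)$ be the subgroup generated by the root elements $x_\gamma(r)$, and let $\Ea(R)$ be its image in $\bfGa(R)$. If $R$ is a field, then $E(R)=\bfG(R)$.

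\begin{mthm}\label{A}
Let $\Phi$ be of type $B_n$, $C_n$ $(n\ge2)$, $F_4$ or $G_2$. There is an integer $N\geq 1$, depending only on $\Phi$, with the following property. Let $R$ be a ring which contains an infinite field of characteristic different from $2$ and $3$, or in which $N$ is invertible. Let $f\colon E(R)\to H$ be any homomorphism with dense image into any topological group.

Then there are a topological ring $A$, a ring homomorphism $\iota\colon R\to A$ with dense image, and a continuous homomorphism $\pi\colon H\to\bfGa(A)$ such that:
\begin{enumerate}
\item $\pi\circ f$ is the natural map $E(R)\to\bfGa(A)$ induced by $\iota$;
\item the kernel of $\pi$ is the center of $H$;
\item for each root $\gamma$ there is an embedding of topological groups $\chi_\gamma\colon (A,+)\to H$ with $\chi_\gamma\circ\iota=f\circ x_\gamma$. In particular, $\pi(H)$ contains $\Ea(A)$.
\end{enumerate}
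\end{mthm}

Every topological ring in which $R$ has dense image arises in this way. The theorem applies to $\mathrm{Sp}_{2n}(\mathbb R)$ and $\mathrm{Sp}_{2n}(\bbQ)$ as abstract groups. It also applies to the $S$-arithmetic lattices $\bfG(\bbZ[1/N])$, for which it is a superrigidity theorem with no condition on the target group.

The same method converts questions of minimality for groups into questions about fields. A ring topology $\tau$ on $F$ induces a group topology $\cT_\tau$ on every group of matrices over $F$.

\begin{mthm}\label{B}
Let $\Phi$ be as in Theorem~\ref{A}, and let $F$ be an infinite field of characteristic different from $2$ and $3$.
\begin{enumerate}
\item Let $\Ea(F)\le\Gamma\le\bfGa(F)$. Every group topology on $\Gamma$ refines $\cT_\tau$ for some ring topology $\tau$ on $F$. The map $\tau\mapsto\cT_\tau$ is a bijection from the minimal ring topologies on $F$ to the minimal group topologies on $\Gamma$.
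\item Suppose that $F$ is complete for a non-trivial absolute value, or that $\Phi$ is of type $F_4$ or $G_2$ and $F$ is complete for a minimal ring topology. Then $\bfG(F)$ is sealed.
\end{enumerate}
\end{mthm}

This leads to the question of which fields are minimal. Following Nachbin \cite{Nac}, a topological field $F$ is \emph{strictly minimal} if its own topology is the only Hausdorff topology making $F$ a topological vector space over itself. Such a field is minimal. For local fields, this is the rigidity of scalar multiplication on which \cite{BL} is built.

The classical examples are the fields topologized by a non-trivial valuation or absolute value. They are called \emph{locally retrobounded}, or \emph{of type V}, and they satisfy the following condition:
\begin{equation}\tag{V}\label{V}
\text{if $x_iy_i\to0$, then the nets $(x_i)$ and $(y_i)$ cannot both stay outside a neighborhood of $0$.}
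\end{equation}
Whether there are other strictly minimal fields is an old problem, see \cite{Nac,War,MS}. To our knowledge it has remained open, for minimal fields as well.

\begin{mthm}\label{C}
Let $F$ be a rational function field $k(t_1,t_2,\dots)$ over any field $k$, or an algebraically closed field of infinite transcendence degree. Then $F$ has a metrizable, strictly minimal field topology which does not satisfy \eqref{V}. In every characteristic there is a Polish field with these properties.
\end{mthm}

Together, Theorems~\ref{B} and~\ref{C} show that $\mathrm{PSp}_{2n}(\bbC)$, $n\ge 2$, has a minimal group topology induced by no valuation or absolute value on $\bbC$. They also give simple sealed Polish groups $G_2(K)$ over fields $K$ that are not of type V.

\subsection{Previous literature}
The study of closed homomorphic images begins with Omori \cite{Om} and Goto \cite{Goto} for Lie groups, and continues in \cite{BG,BL}. Megrelishvili and Shlossberg \cite{MS} study minimality of matrix groups over subfields of local fields. Discontinuous homomorphisms are abundant: every Lie group embeds in the symmetric group of a countable set, by Thomas \cite{Tho} in the linear case and by Monod and Thom \cite{MT} in general.

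Results of the form of Theorem~\ref{A} were known for special targets. For linear targets see Borel and Tits \cite{BT} and Rapinchuk \cite{Rap}. For arithmetic groups and locally compact targets see Shalom and Willis \cite{SW}. Turning the closure of a root subgroup into a ring is a known device, used for the Zariski closure in \cite{KS,Rap}.

Our algebraic input is the existence of identities with constants in groups with two root lengths. These are due to Golubchik and Mikhalev \cite{GM}, Tomanov \cite{Tom} and Gordeev \cite{Gor}. Stepanov \cite{Ste12} used them to describe the subgroups between $E(R)$ and $\bfG(S)$, for rings $R\subset S$, in types $B$, $C$ and $F_4$. In those types, Proposition~\ref{prop:all} below is essentially his theorem applied to a generic point, and the extraction of root elements in Lemma~\ref{lem:one} follows his strategy. We give a direct proof which includes $G_2$.

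\subsection{A note on the hypotheses}
The presence of two root lengths is essential.

\begin{mthm}\label{D}
Let $\Phi$ be simply laced, and let $F$ have infinite transcendence degree over its prime field. Then $\Ea(F)$ has a non-discrete group topology in which every root subgroup is discrete. In particular, the conclusion of Theorem~\ref{A} fails for $R=F$.
\end{mthm}

We do not treat non-split groups, and Theorems~\ref{A} and~\ref{B} leave out characteristics $2$ and $3$. We have not computed $N$.

\subsection{Description of the paper}
Section~\ref{sec:baby} displays the basic identity in the symplectic group, and Section~\ref{sec:prelim} collects facts on Chevalley groups. In Section~\ref{sec:words} we show that every regular function on $\bfGa$ is computed by a group word. Theorems~\ref{A} and~\ref{B} are deduced in Sections~\ref{sec:images} and~\ref{sec:minimal}. Section~\ref{sec:field}, which can be read on its own, proves Theorem~\ref{C} by means of a random valuation. Section~\ref{sec:laced} proves Theorem~\ref{D}.

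\section{Baby case}\label{sec:baby}

Consider $\mathrm{Sp}_{2n}(F)$, where $n\ge2$ and $F$ has characteristic different from $2$. We write $[a,b]=aba^{-1}b^{-1}$. Fix a vector $e\neq0$. For vectors $v$ and $u$ with $\langle u,e\rangle=0$, set
\[
T_v(s)\colon x\mapsto x+s\langle x,v\rangle v,\qquad
S_u\colon x\mapsto x+\langle x,u\rangle e+\langle x,e\rangle u .
\]
These maps are symplectic, the maps $T_e(s)$ form a long root subgroup, and $[S_u,S_{u'}]=T_e(2\langle u',u\rangle)$.

Let $h$ be a non-central involution. Every symplectic involution $y$ satisfies $\langle x,yx\rangle=\langle yx,x\rangle$, so $\langle x,yx\rangle=0$ for all $x$. Take $y=g^{-1}hg$ and $v=ye$. The transvection $z=yT_e(1)y^{-1}=T_v(1)$ then fixes $e$, whatever $g$ is. Hence $zS_uz^{-1}=S_{zu}$, and
\[
[\,zS_uz^{-1},\,S_u\,]=T_e\bigl(2\langle u,\,g^{-1}hge\rangle^2\bigr).
\]

The left side is obtained from $g$ and fixed elements by group operations. It is therefore continuous in $g$ for \emph{every} group topology. So every group topology makes the polynomial $\langle u,g^{-1}hge\rangle^2$ continuous, once $F$ is topologized as the root subgroup. The polynomials with this property form an algebra, which is invariant under left and right translation. We will see that this forces it to contain all regular functions on the adjoint group.

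\section{Preliminaries}\label{sec:prelim}

Until the end of Section~\ref{sec:minimal}, $\Phi$ has two root lengths and $\theta$ is its highest root, which is long. We write $g\mapsto\bar g$ for the isogeny $\bfG\to\bfGa$. Its kernel is the center of $\bfG$, which is trivial or $\mu_2$. For the standard facts below see \cite{St}.

\subsection{Topologies on groups of points}
If $A$ is a topological ring, we give $\bfGa(A)$ the coarsest topology for which all regular functions $\bfGa(A)\to A$ are continuous, and similarly for $\bfG(A)$. These are group topologies, because multiplication and inversion are polynomial. Each root map $\bar x_\gamma\colon A\to\bfGa(A)$ is a topological embedding, because it comes from a closed immersion.

We use one result on Chevalley groups over rings.

\begin{thm}[Taddei \cite{Tad}]\label{thm:taddei}
For every ring $S$, the subgroup $\Ea(S)$ is normal in $\bfGa(S)$.
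\end{thm}

\subsection{The grading defined by a long root}\label{ssec:grading}
Let $F$ be a field of characteristic different from $2$ and $3$. In this subsection we identify algebraic groups and Lie algebras with their points over an algebraic closure of $F$.

The Lie algebra $\fg$ of $\bfG$ is simple. Let $X_\gamma$ be the root vectors of a Chevalley basis, and let $\kappa$ be the non-degenerate invariant symmetric form with $\kappa(X_\theta,X_{-\theta})=1$. The coroot $\theta^\vee$ defines a grading
\[
\fg=\fg_{-2}\oplus\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\fg_2,
\]
in which $\fg_{\pm2}$ is spanned by $X_{\pm\theta}$. We write $Y_j$ for the component of $Y$ in $\fg_j$. Then $Y_{-2}=\kappa(X_\theta,Y)X_{-\theta}$.

The map $\ad X_\theta\colon\fg_{-1}\to\fg_1$ is bijective. The bracket $\fg_1\times\fg_1\to\fg_2$ is non-degenerate, since the structure constants are invertible in $F$. The action of $\fg_0$ on $\fg_1$ is faithful. Indeed, an element of $\fg_0$ that kills $\fg_1$ also kills the dual module $\fg_{-1}$. The subalgebra generated by $\fg_{\pm1}$ is an ideal, so such an element is central, hence zero.

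The stabilizer of the line $\fg_2$ is a parabolic subgroup $\bfP$ with Lie algebra $\fg_{\ge0}$. Its unipotent radical $\bfU$ is two-step nilpotent. The exponential $\exp\colon\fg_{\ge1}\to\bfU$ is a $\bfP$-equivariant isomorphism of varieties, and
\begin{equation}\label{eq:heis}
[\exp V,\exp V']=\exp[V_1,V_1']\in x_\theta(\mathbf G_a).
\end{equation}

Let $\cO=\Ad(\bfG)X_\theta$. This set is stable under non-zero scalars.

\begin{lemma}\label{lem:long}
Let $Y=\Ad(g)X_\theta$ and $z=gx_\theta(1)g^{-1}$.
\begin{enumerate}
\item $\Ad(z)V=V+[Y,V]-\kappa(Y,V)Y$ for all $V\in\fg$.
\item If $Y\in\fg_{\ge0}$, then $z\in\bfP$.
\item If $Y\in\fg_{\ge1}$, then $z=\exp Y\in\bfU$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(\ad X_\theta)^2V=-2\kappa(X_\theta,V)X_\theta$ and $(\ad X_\theta)^3=0$. This gives (1) for $g=1$, and the general case follows by conjugation. If $Y\in\fg_{\ge0}$, then (1) shows that $\Ad(z)$ preserves $\fg_2$. If $Y\in\fg_{\ge1}$, then $z$ and $\exp Y$ have the same adjoint action, so they differ by a central element. Both are unipotent, so they are equal.
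\end{proof}

\subsection{Root elements in overgroups}
The next lemma is standard, compare \cite{Ste12}.

\begin{lemma}\label{lem:subring}
Let $F$ be as above, let $S$ be an $F$-algebra, and let $\bfG(F)\le\Lambda\le\bfG(S)$. Then the set $\{s\in S: x_\gamma(s)\in\Lambda\}$ does not depend on $\gamma$, and it is an $F$-subalgebra of $S$.
\end{lemma}

\begin{proof}
The set is an additive group containing $F$. By the action of the Weyl group it depends only on the length of $\gamma$. Call the two sets $S_{\r{long}}$ and $S_{\mathrm{short}}$. Conjugation by $\gamma^\vee(c)$ multiplies the parameter of $x_\gamma$ by $c^2$, and squares generate $F$ additively. So both sets are $F$-subspaces.

Choose a short root $\gamma$ of degree one. Then $\theta-\gamma$ is short as well, and $[x_\gamma(a),x_{\theta-\gamma}(b)]=x_\theta(cab)$ with $c\in F^*$. Hence $S_{\mathrm{short}}\cdot S_{\mathrm{short}}\subset S_{\mathrm{long}}$, and in particular $S_{\mathrm{short}}\subset S_{\mathrm{long}}$. It remains to prove the reverse inclusion.

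Let $a\in S_{\mathrm{long}}$. Let $\beta,\gamma$ be a base of a subsystem of type $B_2$ or $G_2$, with $\beta$ long. In type $B_2$,
\[
[x_\beta(a),x_\gamma(1)]=x_{\beta+\gamma}(\pm a)\,x_{\beta+2\gamma}(\pm a).
\]
Here $\beta+2\gamma$ is long and $\beta+\gamma$ is short, so $a\in S_{\mathrm{short}}$.

In type $G_2$ the long roots form a system of type $A_2$, so $S_{\mathrm{long}}$ is a ring. For $b=\pm1$, remove from $[x_\beta(ba),x_\gamma(b)]$ the two factors belonging to long roots. This gives
\[
x_{\beta+\gamma}(\varepsilon a)\,x_{\beta+2\gamma}(\varepsilon' ba)\in\Lambda,
\]
with signs $\varepsilon,\varepsilon'$ independent of $b$. The product of these two elements is $x_{\beta+\gamma}(2\varepsilon a)\,x_{2\beta+3\gamma}(\pm3a^2)$. As $2\beta+3\gamma$ is long, we again get $a\in S_{\mathrm{short}}$.
\end{proof}

\section{Regular functions as words}\label{sec:words}

\begin{definition}
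A \emph{word over a ring $k$} is an element of the free product of $E(k)$ with a free group on finitely many letters.
\end{definition}

Let $R$ be a $k$-algebra. A word $w$ in $m$ letters defines a map $\bfG(R)^m\to\bfG(R)$. If $f\colon E(R)\to H$ is a homomorphism into a topological group, then $w$ also defines a map $H^m\to H$, the constants being interpreted through $f$. The latter map is continuous.

In \S\ref{ssec:small} and \S\ref{ssec:extract}, $F$ is an infinite field of characteristic different from $2$ and $3$, and we keep the conventions of \S\ref{ssec:grading}.

\subsection{Small elements}\label{ssec:small}
The following lemma is a form of the identities of \cite{Tom,Gor}. We include a proof, as we need the element $h$ to be $F$-rational.

\begin{lemma}\label{lem:small}
There is a non-central $h\in\bfG(F)$ such that $\kappa(X,\Ad(h)X)=0$ for all $X\in\cO$.
\end{lemma}

\begin{proof}
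\emph{Types $B_n$, $C_n$ and $F_4$.} We first find $h\in\bfG(F)$ such that $\Ad(h)$ has order two, and $h$ is conjugate in $\bfG$ to an element of the standard torus $\bfT$ on which all long roots equal $1$.

In type $C_n$ take $h=\theta^\vee(-1)$. In type $F_4$ take $h=\gamma^\vee(-1)$ with $\gamma$ short. In type $B_n$ write $\bfG=\mathrm{Spin}(q)$. Since $q$ is isotropic, there is a rational vector $e$ with $q(e)=\operatorname{disc}(q)$. The isometry which fixes $e$ and equals $-1$ on $e^\perp$ has trivial spinor norm. Let $h\in\bfG(F)$ be a lift of it.

Suppose that $X\in\cO$ and $Y=\Ad(h)X$ satisfy $\kappa(X,Y)\ne0$. After conjugating the triple $(h,X,Y)$, we may assume that $X=X_\theta$. The maximal unipotent subgroup defined by the positive roots fixes $X_\theta$. By the Bruhat decomposition, it moves $Y$ to a multiple of a long root vector, and $\kappa(X,Y)\neq0$ forces this root to be $-\theta$. So we may assume that $X$, $Y$ and $[X,Y]$ span the subalgebra $\mathfrak{sl}_2$ of the root $\theta$.

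The operator $\Ad(h)$ exchanges $X$ and $Y$, so it equals $-1$ on the plane spanned by $X-Y$ and $[X,Y]$. Every plane in $\mathfrak{sl}_2$ contains a non-zero nilpotent element, and here such an element lies in $\cO$. Conjugating again, we obtain $\Ad(h)X_\theta=-X_\theta$.

Now $h$ is a semisimple element of $\bfP$. It is therefore conjugate in $\bfP$ to some $t\in\bfT$, and $\theta(t)=-1$. But conjugate elements of $\bfT$ are conjugate under the Weyl group, which permutes the long roots. This contradicts the choice of $h$.

\emph{Type $G_2$.} Write $\bfG=\mathrm{Aut}(C)$, where $C$ is the split octonion algebra. Let $(\cdot,\cdot)$ be the bilinear form of its norm, and $C_0$ the subspace of trace zero. Choose a rational $e\in C_0$ with $e^2=-3$, and let $K$ be the subalgebra spanned by $1$ and $e$. The element $\zeta=(-1+e)/2$ has order three and norm one. Let $h$ be the identity on $K$ and left multiplication by $\zeta$ on $K^\perp$. Then $h\in\bfG(F)$, because the pointwise stabilizer of $K$ is the special unitary group of the rank three $K$-module $K^\perp$, see \cite{Jac}.

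The cocharacter $\theta^\vee$ has weights $-1,0,1$ on $C$. The image of $X_\theta$ is the weight space of weight $1$, which is a plane. Thus each $X\in\cO$ has as its image a totally isotropic plane $\Pi\subset C_0$ with $\Pi\cdot\Pi=0$. Being skew, $X$ is proportional to
\[
a\wedge b\colon x\mapsto(a,x)b-(b,x)a
\]
for any basis $a,b$ of $\Pi$. Choose the basis so that $(a,e)=0$. Then $ha=(-a+ea)/2$. For $x\in\Pi$ we have $(a,x)=0$ and $(ea,x)=-(e,xa)=0$. So $ha$ is orthogonal to $\Pi$.

Finally, $\kappa$ is proportional to the trace form on $C_0$, and
\[
\operatorname{tr}\bigl((a\wedge b)(ha\wedge hb)\bigr)=2\bigl((a,hb)(b,ha)-(a,ha)(b,hb)\bigr)=0. \qedhere
\]
\end{proof}

\subsection{The algebra of verbal functions}\label{ssec:extract}
Let $\cA\subset F[\bfG]$ be the set of regular functions $\varphi$ for which there is a word $w$ over $F$ with
\[
w(g)=x_\theta(\varphi(g))\qquad\text{for all }g\in\bfG .
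\]
Since $\bfG$ is smooth, this is the same as the equality $w(\xi)=x_\theta(\varphi)$ at the generic point $\xi\in\bfG(F[\bfG])$. Apply Lemma~\ref{lem:subring} to the group generated by $\bfG(F)$ and $\xi$. It shows that $\cA$ is an $F$-subalgebra. Substituting $aga'$ for $g$ shows that $\cA$ is stable under left and right translation by $\bfG(F)$.

\begin{lemma}\label{lem:one}
There are a non-zero $\psi\in\cA$ and $d\in\{1,2,3\}$ such that $\psi(g\,\theta^\vee(t))=t^d\psi(g)$ for all $g$ and $t$.
\end{lemma}

\begin{proof}
Suppose that a word $w$ takes all its values in $\bfU$, and write $w(g)=\exp V(g)$. By \eqref{eq:heis}, for each root $\gamma$ of degree one,
\[
[w(g),x_\gamma(1)]=\exp[V_1(g),X_\gamma].
\]
The bracket on $\fg_1$ is non-degenerate. Hence all linear coordinates of $V_1(g)$ belong to $\cA$.

Take $h$ from Lemma~\ref{lem:small}, and set
\[
y=g^{-1}hg,\qquad Y(g)=\Ad(y)X_\theta,\qquad z(g)=yx_\theta(1)y^{-1}.
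\]
Then $z$ is a word, and $\kappa(X_\theta,Y(g))=0$ for all $g$ by that lemma. Let $j$ be the least degree for which $Y_j$ is not identically zero. We have just seen that $j\ge-1$. If $j=2$, then all conjugates of $h$ lie in $\bfP$, which is impossible because $h$ is not central.

We claim that the linear coordinates of $Y_j$ belong to $\cA$. In each case we use Lemma~\ref{lem:long} to produce words with values in $\bfU$.
\begin{itemize}
\item If $j=1$, take $w=z$. Then $V_1=Y_1$.
\item If $j=0$, then $z$ takes values in $\bfP$. For a root $\gamma$ of degree one, take $w=zx_\gamma(1)z^{-1}$. Since $\kappa(Y,X_\gamma)=0$, we get $V_1=X_\gamma+[Y_0,X_\gamma]$. As $\fg_0$ acts faithfully on $\fg_1$, these vectors determine $Y_0$ linearly.
\item If $j=-1$, take $w=zx_\theta(1)z^{-1}$. Since $\kappa(Y,X_\theta)=0$, we have $\Ad(z)X_\theta=X_\theta+[Y,X_\theta]\in\fg_{\ge1}$. So $w$ takes values in $\bfU$, and $V_1=[Y_{-1},X_\theta]$ determines $Y_{-1}$ linearly.
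\end{itemize}
This proves the claim. Finally, $Y(g\,\theta^\vee(t))=t^2\Ad(\theta^\vee(t))^{-1}Y(g)$. Any non-zero coordinate of $Y_j$ is therefore a function as required, with $d=2-j$.
\end{proof}

\begin{prop}\label{prop:all}
The algebra $\cA$ contains $F[\bfGa]$.
\end{prop}

\begin{proof}
Let $M\subset\cA$ be the span of the right translates of $\psi$ by $\bfG(F)$. It is finite-dimensional. Since $\bfG(F)$ is Zariski dense, $M$ is the space of a representation $\rho$ of $\bfG$. The evaluations at points $b\in\bfG(F)$ span the dual of $M$. So the matrix coefficients of $\rho$ are spanned by the functions $g\mapsto v(bg)$ with $v\in M$, and these lie in $\cA$.

As $\bfG$ has no non-trivial characters, $\rho$ takes values in $\mathrm{SL}(M)$, which is closed in $\mathrm{End}(M)$. Thus $\bfG/\ker\rho\to\mathrm{End}(M)$ is a closed immersion, where $\ker\rho$ is the scheme-theoretic kernel. It follows that the matrix coefficients generate $F[\bfG/\ker\rho]$, and so $F[\bfG/\ker\rho]\subset\cA$.

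The differential of $\theta^\vee$ acts on $\psi$ by the scalar $d$, which is non-zero in $F$. Hence the differential of $\rho$ is non-zero, and it is injective because $\fg$ is simple. So $\ker\rho$ is an \'etale normal subgroup of a connected group, and is central. Therefore $F[\bfGa]\subset F[\bfG/\ker\rho]$.
\end{proof}

\subsection{Words over a base ring}

\begin{thm}\label{thm:words}
There is a multiple $N$ of $6$, depending only on $\Phi$, for which the following holds. Let $k$ be $\bbZ[1/N]$, or an infinite field of characteristic different from $2$ and $3$. Then there are words $u_\gamma$ $(\gamma\in\Phi)$, $\mu$ and $w_\varphi$ $(\varphi\in k[\bfGa])$ over $k$ such that
\[
u_\gamma(x_\theta(s))=x_\gamma(s),\qquad
\mu(x_\theta(s),x_\theta(t))=x_\theta(st),\qquad
w_\varphi(g)=x_\theta(\varphi(\bar g))
\]
for every $k$-algebra $R$, all $s,t\in R$ and all $g\in\bfG(R)$.
\end{thm}

\begin{proof}
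Suppose first that $k$ is a field. To get $u_\gamma$, apply Lemma~\ref{lem:subring} to the subgroup of $\bfG(k[s])$ generated by $\bfG(k)$ and $x_\theta(s)$. To get $\mu$, apply it to the subgroup of $\bfG(k[s,t])$ generated by $\bfG(k)$, $x_\theta(s)$ and $x_\theta(t)$. The words $w_\varphi$ come from Proposition~\ref{prop:all}. All these identities hold at generic points, so they specialize to every $k$-algebra.

Now take, over $\bbQ$, the words $u_\gamma$ and $\mu$, and the words $w_\varphi$ for a finite generating set of the ring $\bbZ[\bfGa]$. They involve finitely many constants, and these lie in $E(\bbZ[1/N])$ for a suitable $N$. The identities remain true over $\bbZ[1/N]$, because the coordinate rings concerned are torsion-free. The functions $\varphi$ admitting a word include the constants and are closed under sums. Thanks to $\mu$, they are also closed under products. Hence they exhaust $\bbZ[1/N][\bfGa]$.
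\end{proof}

\section{Homomorphic images}\label{sec:images}

\begin{proof}[Proof of Theorem~\ref{A}]
By hypothesis, $R$ is an algebra over one of the rings $k$ of Theorem~\ref{thm:words}. We evaluate the words of that theorem in $H$. We will repeatedly use that two continuous maps into a Hausdorff space are equal if they agree on a dense set.

\emph{The ring.} Let $\iota=f\circ x_\theta$, and let $A$ be the closure of $\iota(R)$ in $H$. This is an abelian group, which we write additively. The continuous map $\mu\colon H\times H\to H$ sends $(\iota(s),\iota(t))$ to $\iota(st)$, so it restricts to a map $A\times A\to A$. The ring axioms hold on $\iota(R)$, hence on $A$. Thus $A$ is a topological ring and $\iota$ is a ring homomorphism.

Let $\chi_\gamma\colon A\to H$ be the restriction of $u_\gamma$. It is continuous and satisfies $\chi_\gamma\circ\iota=f\circ x_\gamma$. By density, it is a homomorphism.

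\emph{The map $\pi$.} For $g\in E(R)$ and $\varphi\in k[\bfGa]$ we have $w_\varphi(f(g))=\iota(\varphi(\bar g))$. So $w_\varphi$ maps $H$ continuously into $A$. For $h\in f(E(R))$, the map
\[
\pi(h)\colon k[\bfGa]\to A,\qquad\varphi\mapsto w_\varphi(h),
\]
is a homomorphism of $k$-algebras. By density, the same is true for every $h\in H$. Hence $\pi(h)$ is a point of $\bfGa(A)$.

The map $\pi$ is continuous and satisfies (1). It is multiplicative on a dense subgroup, so it is a homomorphism. Density also gives $\pi\circ\chi_\gamma=\bar x_\gamma$. Since $\bar x_\gamma$ is an embedding, so is $\chi_\gamma$. This proves (3).

\emph{The kernel.} Fix a root $\gamma$. Apply Theorem~\ref{thm:taddei} to the ring $S=k[\bfGa][s]$ and the generic point $\eta$ of $\bfGa$. We obtain roots $\delta_i$ and elements $\varphi_i\in S$ with
\[
\eta\,\bar x_\gamma(s)\,\eta^{-1}=\prod_i\bar x_{\delta_i}(\varphi_i).
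\]
The scheme $\bfG\times\mathbb A^1$ is connected and the center of $\bfG$ is \'etale over $k$. So there is a constant central element $c$ such that, identically in $g$ and $s$,
\[
g\,x_\gamma(s)\,g^{-1}=c\prod_i x_{\delta_i}(\varphi_i(\bar g,s)).
\]
Taking $g=1$ and $s=0$ shows that $c\in E(k)$. Now fix $r\in R$, and define a continuous map
\[
\Psi\colon\bfGa(A)\to H,\qquad
\Psi(a)=f(c)\prod_i\chi_{\delta_i}\bigl(\varphi_i(a,\iota(r))\bigr).
\]
The equality
\[
h\,f(x_\gamma(r))\,h^{-1}=\Psi(\pi(h))
\]
holds for $h\in f(E(R))$, and therefore for all $h\in H$. If $\pi(h)=1=\pi(1)$, it shows that $h$ commutes with $f(x_\gamma(r))$. These elements generate a dense subgroup, so $\ker\pi$ is central.

Conversely, let $h$ be central, and let $a=\Ad(\pi(h))$, an automorphism of the Chevalley Lie algebra $\fg_A$ over $A$. It commutes with each $\Ad x_\gamma(1)$. Since $6$ is invertible and $(\ad X_\gamma)^4=0$, it commutes with the logarithm $\ad X_\gamma$. Thus $aX_\gamma-X_\gamma$ is central in $\fg_A$. The map $\ad$ is injective over every residue field of $\bbZ[1/6]$, hence split injective over that ring, so $\fg_A$ has trivial center. The $X_\gamma$ generate $\fg_A$, so $a=1$ and $\pi(h)=1$. This proves (2).
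\end{proof}

\section{Minimal and sealed groups}\label{sec:minimal}

\begin{proof}[Proof of Theorem~\ref{B}]
(1) The identities of Theorem~\ref{thm:words}, with $k=F$, descend to $\bfGa$, because $\bfG\to\bfGa$ is onto over an algebraic closure of $F$. In particular they hold in $\Gamma$.

Let $\cT$ be a group topology on $\Gamma$, and let $\tau(\cT)$ be its pullback to $F$ under $\bar x_\theta$. The word $\mu$ shows that $\tau(\cT)$ is a ring topology. The words $w_\varphi$ show that every regular function is continuous from $\cT$ to $\tau(\cT)$. Together with the fact that $\bar x_\theta$ is an embedding, this gives
\begin{equation}\label{eq:galois}
\cT\ge\cT_{\tau(\cT)},\qquad\tau(\cT_\sigma)=\sigma
\end{equation}
for every group topology $\cT$ and every ring topology $\sigma$. Both assignments preserve the order.

Suppose that $\cT$ is minimal. Then $\cT=\cT_\tau$, where $\tau=\tau(\cT)$. If $\sigma\le\tau$, then $\cT_\sigma\le\cT$, so $\cT_\sigma=\cT$ and $\sigma=\tau$. Thus $\tau$ is minimal.

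Conversely, suppose that $\tau$ is minimal and $\cT\le\cT_\tau$. Then $\tau(\cT)\le\tau$, so $\tau(\cT)=\tau$. By \eqref{eq:galois}, $\cT=\cT_\tau$. Thus $\cT_\tau$ is minimal.

(2) In both cases $F$ is complete and minimal, since the topology of a non-trivial absolute value is strictly minimal \cite{Nac}. In both cases the map $\bfG(F)\to\bfGa(F)$ is open. For $F_4$ and $G_2$ it is an isomorphism. For a complete absolute value, apply the inverse function theorem to the \'etale morphism $\bfG\to\bfGa$. Let $Z$ be the finite kernel of this map. Then $\Ea(F)$ is open and closed in $\bfGa(F)$, and it is topologically isomorphic to $\bfG(F)/Z$.

Let $f\colon\bfG(F)\to H$ be a non-trivial continuous homomorphism with dense image, and apply Theorem~\ref{A}. The ring $A$ is non-zero, so the continuous map $\iota\colon F\to A$ is injective. By minimality it is an embedding. By completeness its image is closed, so $A=F$.

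Hence $\pi$ maps $H$ continuously into $\Ea(F)\cong\bfG(F)/Z$. Compose it with the continuous map $\bfG(F)/Z\to H/f(Z)$ induced by $f$. The result agrees with the quotient map $H\to H/f(Z)$ on a dense subgroup, and so everywhere. Therefore $f$ is onto.
\end{proof}

\begin{cor}
Let $\Phi$ and $F$ be as in Theorem~\ref{B}. The Polish group topologies on $\bfGa(F)$ are exactly the topologies $\cT_\tau$, where $\tau$ is a Polish ring topology on $F$.
\end{cor}

\begin{proof}
If $\tau$ is Polish, then so is $\cT_\tau$. Conversely, let $\cT$ be Polish and put $\tau=\tau(\cT)$. The root subgroups are closed for $\cT_\tau$, hence for $\cT$ by \eqref{eq:galois}. So $\tau$ and $\cT_\tau$ are Polish, and the open mapping theorem gives $\cT=\cT_\tau$.
\end{proof}

\section{Rigidity of scalar multiplication without a valuation}\label{sec:field}

The topology in Theorem~\ref{C} is that of convergence in probability for a random valuation of infinite rank. The valuation is built from independent choices, in such a way that smallness at a deep level depends only on the late choices.

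\subsection{A random valuation}
Suppose that $F$ is the union of a tower of subfields $F_0\subset F_1\subset\cdots$. Suppose also that for each $n\ge1$ we are given an element $t_n\in F_n$ and two places
\[
\rho_{n,0},\ \rho_{n,1}\colon F_n\to F_{n-1}\cup\{\infty\},
\]
which are the identity on $F_{n-1}$ and satisfy $\rho_{n,b}(t_n)=b$.

The fields in Theorem~\ref{C} have this form. For $k(t_1,t_2,\dots)$, take $F_n=k(t_1,\dots,t_n)$. For an algebraically closed field, choose $t_1,t_2,\dots$ from a transcendence basis, and let $F_n$ be the algebraic closure of the field generated by all the basis elements other than $t_{n+1},t_{n+2},\dots$. The place $t_n\mapsto b$ of $F_{n-1}(t_n)$ extends to $F_n$. The residue field of the extension is algebraic over $F_{n-1}$, hence equal to it.

Let $\bbP$ be the fair coin measure on the space of sequences $\omega\in\{0,1\}^{\mathbb N}$. For each $\omega$ and $n$, the compositions
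\[
\rho_{n+1,\omega_{n+1}}\circ\cdots\circ\rho_{M,\omega_M}\colon F_M\to F_n\cup\{\infty\},\qquad M>n,
\]
are compatible, and they define a place of $F$. Let $O_n(\omega)$ be its valuation ring and $\fm_n(\omega)$ its maximal ideal. The following facts are immediate.
\begin{enumerate}
\item[(a)] $F_n\subset O_n(\omega)$ and $\fm_{n+1}(\omega)\subset\fm_n(\omega)$.
\item[(b)] $O_n(\omega)\cap F_M$ depends only on the coordinates $\omega_j$ with $n<j\le M$.
\item[(c)] For $j>n$ we have $t_j-\omega_j\in\fm_n(\omega)$. So the non-zero element $p_j=t_j(t_j-1)$ lies in $\fm_n(\omega)$ for every $\omega$.
\end{enumerate}
For $n\ge1$, set
\[
U_n=\bigl\{x\in F:\ \bbP\bigl(x\notin\fm_n(\omega)\bigr)\le2^{-n}\bigr\}.
\]

\begin{lemma}\label{lem:top}
The sets $U_n$ are a base of neighborhoods of $0$ for a metrizable field topology $\tau$ on $F$. This topology does not satisfy \eqref{V}.
\end{lemma}

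\begin{proof}
The sets $U_n$ are symmetric and decreasing, and $U_n$ contains both $U_{n+1}+U_{n+1}$ and $U_{n+1}U_{n+1}$. By (a), $F_nU_n\subset U_n$ and $U_n\cap F_n=\{0\}$. So we get a Hausdorff ring topology with a countable base at $0$. If $x\in U_n$, then $(1+x)^{-1}-1\in U_n$, so inversion is continuous.

By (c), $t_j(t_j-1)\to0$. For $j>2$, each of $t_j$ and $t_j-1$ lies outside $\fm_2(\omega)$ with probability $1/2$. So neither lies in $U_2$.
\end{proof}

\subsection{Strict minimality}

\begin{prop}\label{prop:strict}
The field $(F,\tau)$ is strictly minimal.
\end{prop}

\begin{proof}
Let $\sigma$ be a Hausdorff topology making $F$ a topological vector space over $(F,\tau)$. Continuity of $x\mapsto x\cdot1$ gives $\sigma\le\tau$. Assume that $\sigma\ne\tau$. Then there is an $n$ such that no $\sigma$-neighborhood of $0$ is contained in $U_n$.

Make the following choices, in this order.
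\begin{itemize}
\item A $\sigma$-neighborhood $W_0$ of $0$ with $1\notin W_0+W_0$, and an integer $m\ge n$ with $U_m\subset W_0$.
\item An integer $r$ with $(1-2^{-n})^r\le2^{-m}$, and a $\sigma$-neighborhood $W$ of $0$ such that any sum of $r$ elements of $W$ lies in $W_0$.
\item An integer $N_1\ge m$ and a $\sigma$-neighborhood $W'$ of $0$ with $U_{N_1}W'\subset W$.
\end{itemize}

We construct integers $N_1<\dots<N_{r+1}$, events $B_1,\dots,B_r$, and elements $z_i=a_iy_i$ of $F$ with the following properties.
\begin{enumerate}
\item[(i)] $y_i\in W'$, and $a_i\in\fm_{N_i}(\omega)$ for every $\omega$.
\item[(ii)] $1-z_i\in\fm_{N_i}(\omega)$ for $\omega\in B_i$, and $z_i\in\fm_{N_i}(\omega)$ for $\omega\notin B_i$.
\item[(iii)] $\bbP(B_i)>2^{-n}$, and $B_i$ depends only on the coordinates $\omega_j$ with $N_i<j\le N_{i+1}$.
\end{enumerate}

Given $N_i$, put $p=p_{N_i+1}$ and let $v_\omega$ be the valuation of the ring $O_{N_i}(\omega)$. By (c), $v_\omega(p)>0$ for every $\omega$. The set $pW'$ is a $\sigma$-neighborhood of $0$, so it contains an element $x\notin U_n$. Choose $N_{i+1}>N_i$ with $x\in F_{N_{i+1}}$.

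By (b), the $v_\omega$ have only finitely many restrictions to $F_{N_{i+1}}$, up to equivalence. For each restriction, the equation $d\,v_\omega(x)=v_\omega(p)$ has at most one integer solution $d$. Fix $d\ge2$ which solves none of these equations, and set
\[
B_i=\{\omega: d\,v_\omega(x)<v_\omega(p)\},\qquad
y_i=\frac xp,\qquad a_i=\frac{px^{d-1}}{x^d+p},\qquad z_i=\frac{x^d}{x^d+p}.
\]
If $x\notin\fm_n(\omega)$, then $v_\omega(x)\le0$ by (a), and so $\omega\in B_i$. Together with (b), this proves (iii). For $\omega\in B_i$ we have
\[
v_\omega(1-z_i)=v_\omega(p)-d\,v_\omega(x)>0,\qquad v_\omega(a_i)=v_\omega(p)-v_\omega(x)>0 .
\]
For $\omega\notin B_i$ we have $d\,v_\omega(x)>v_\omega(p)>0$, and hence
\[
v_\omega(z_i)=d\,v_\omega(x)-v_\omega(p)>0,\qquad v_\omega(a_i)=(d-1)v_\omega(x)>0 .
\]
This proves (i) and (ii).

By (a) and (ii), each $z_j$ is congruent to $0$ or $1$ modulo $\fm_{N_1}(\omega)$, for every $\omega$. By (i), the element $b_i=a_i\prod_{j<i}(1-z_j)$ therefore lies in $\fm_{N_1}(\omega)$ for every $\omega$. In particular $b_i\in U_{N_1}$, and
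\[
1-\prod_{i=1}^r(1-z_i)=\sum_{i=1}^r b_iy_i\in W_0 .
\]

On the other hand, $\prod_i(1-z_i)$ lies in $\fm_{N_1}(\omega)\subset\fm_m(\omega)$ whenever $\omega$ belongs to some $B_i$. By (iii) the events $B_i$ are independent, and the complement of their union has probability at most $(1-2^{-n})^r\le2^{-m}$. So $\prod_i(1-z_i)\in U_m\subset W_0$. Adding the two elements gives $1\in W_0+W_0$, a contradiction.
\end{proof}

\subsection{Passing to the completion}
The next lemma is classical, see \cite{Nac,War}. We recall the argument.

\begin{lemma}\label{lem:completion}
The completion $K$ of a strictly minimal field $F$ is a strictly minimal topological field.
\end{lemma}

\begin{proof}
By strict minimality, if $v$ is a non-zero vector in a Hausdorff topological vector space over $F$, then $x\mapsto xv$ is an embedding of $F$.

Let $J$ be a proper closed ideal of the ring $K$. Then $F$ embeds in $K/J$. So a net in $F$ which converges to a point of $J$ converges to $0$, and $J=0$. Now let $a\in K$ be non-zero. The embedding $x\mapsto xa$ of $F$ extends to the completion, so the ideal $Ka$ is closed. Hence $Ka=K$, and $K$ is a field.

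Let $\sigma$ be a Hausdorff $K$-vector space topology on $K$. It is coarser than the topology of $K$, and the two agree on $F$. Let $y_i\to0$ for $\sigma$. After passing to a subnet, choose $x_i\in F$ with $x_i-y_i\to0$ in $K$. Then $x_i\to0$ for $\sigma$, hence in $F$, and so $y_i\to0$ in $K$. Thus $\sigma$ is the topology of $K$.

Finally, every ring topology on a field has a coarser field topology \cite{GKO}. By minimality, inversion on $K$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The first assertion follows from Lemma~\ref{lem:top} and Proposition~\ref{prop:strict}. For the second, take $F=k(t_1,t_2,\dots)$ with $k$ a prime field. Then $F$ is countable and metrizable, so its completion is Polish. By Lemma~\ref{lem:completion} the completion is a strictly minimal field. The sequences $t_j$ and $t_j-1$ show that it does not satisfy \eqref{V}.
\end{proof}

\section{A note on simply laced groups}\label{sec:laced}

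In this section $\Phi$ is simply laced. There is no analogue of Lemma~\ref{lem:small}, and one has instead the following result.

\begin{thm}[Stepanov \cite{Ste10}]\label{thm:free}
Let $L$ be an infinite field. There is a non-trivial $g\in\Ea(L[t])$ such that the subgroup generated by $\Ea(L)$ and $g$ is the free product $\Ea(L)*\langle g\rangle$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{D}]
Write a transcendence basis of $F$ as $\{t\}\cup\{t_\alpha:\alpha<\lambda\}$, where $\lambda$ is an infinite cardinal. Let $L_\alpha$ be the algebraic closure in $F$ of the field generated by $t$ and the $t_\beta$ with $\beta<\alpha$. Then $\Gamma=\Ea(F)$ is the increasing union of the groups $\Gamma_\alpha=\Ea(L_\alpha)$.

By Theorem~\ref{thm:free}, there is a non-trivial $g_\alpha\in\Gamma_{\alpha+1}$ with $\langle\Gamma_\alpha,g_\alpha\rangle=\Gamma_\alpha*\langle g_\alpha\rangle$. For $\beta<\lambda$, let
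\[
M_\beta=\bigl\langle\, cg_\alpha c^{-1}:\ \beta\le\alpha<\lambda,\ c\in\Gamma_\alpha\,\bigr\rangle .
\]
These subgroups are non-trivial and decreasing, and $\Gamma_\beta$ normalizes $M_\beta$.

Let $1\ne y\in M_\beta$. Write $y$ in terms of the given generators, with the largest index $\alpha$ as small as possible. Then $y\in\Gamma_\alpha*\langle g_\alpha\rangle$. If $y$ were in $\Gamma_\alpha$, the retraction killing $g_\alpha$ would express it using smaller indices only. So $y\notin\Gamma_\alpha$.

This has two consequences. First, $M_\beta\cap\Gamma_\beta=\{1\}$. Hence the $M_\beta$ are a base of identity neighborhoods for a non-discrete Hausdorff group topology on $\Gamma$. Second, $y$ does not commute with the element $\bar x_\gamma(1)$ of the free factor $\Gamma_\alpha$. As root subgroups are abelian, the open subgroup $M_0$ meets each of them trivially. So they are discrete.

Suppose that the conclusion of Theorem~\ref{A} held for the map $\bfG(F)\to\Gamma$, with this topology on $\Gamma$. By (3), the dense subring $\iota(F)$ of $A$ would be discrete. Then $A$ and $\bfGa(A)$ would be discrete. Since $\Gamma$ has trivial center, (2) would make $\Gamma$ discrete, which it is not.
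\end{proof}

\end{document}
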